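\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\T{\mathbb{T}}
\newcommand\Z{\mathbb{Z}}
\newcommand\one{\mathbf{1}}
\newcommand\cB{\mathcal{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\cM{\mathcal{M}}
\newcommand\cR{\mathcal{R}}
\newcommand\cU{\mathcal{U}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[Loops and corners]{Loops and corners in the global bifurcation diagram of doubly connected rotating patches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

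\begin{abstract}
We follow globally the two branches of $m$-fold rotating patches of the Euler equations that bifurcate from the annulus $\{b<|z|<1\}$, for all $m\geq3$ and all $b$ below the degenerate value $b_m^*$. Either they merge into a loop, or each of them reaches a singular patch. All singularities away from the origin are right-angle corners, and the origin is never singular when $m$ is large. A loop forms if $b>b_m^*-c_0/m$, with $c_0$ an absolute constant, and the branches are disjoint if $b\le 1-4/m$. Thus both scenarios seen in numerical experiments occur, and the window of loops has width of exact order $1/m$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Vortices that rotate rigidly are among the simplest coherent structures of planar inviscid flows. They come in continuous families, which local bifurcation theory describes well near explicit solutions. Much less is known about where these families go. We study this question for the families that start from an annular vortex.

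The flow obeys the Euler equations
\[
\partial_t\omega+\nabla^\perp\psi\cdot\nabla\omega=0,\qquad \psi=\frac1{2\pi}\log|\cdot|*\omega .
\]
By Yudovich's theorem \cite{Y}, the indicator function $\omega=\one_D$ of a bounded open set generates a unique global solution. This patch is a \emph{V-state}, rotating about the origin with angular velocity $\Omega$, when the relative stream function
\begin{equation}\label{Psi}
\Psi=\psi-\tfrac{\Omega}{2}|z|^2,\qquad \Delta\Psi=\one_D-2\Omega,
\end{equation}
is locally constant on $\partial D$.

Simply connected V-states with $m$-fold symmetry were computed by Deem and Zabusky \cite{DZ} and constructed near the disc in \cite{B,HMV}. Computations suggest that their branches end with right-angle corners \cite{WOZ,O}. Hassainia, Masmoudi and Wheeler \cite{HMW} continued these branches until the relative angular velocity of the fluid becomes arbitrarily small somewhere on the boundary. Wang, Zhang and Zhou \cite{WZZ} showed that the singular points of a Lipschitz V-state are right angles. Huang, Tong and Zheng \cite{HTZ} recently constructed simply connected V-states with corners for $m\ge12$ by a fixed point method, which does not connect them to a branch.

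We consider doubly connected domains $D=D_1\setminus\overline{D_2}$, with $\overline{D_2}\subset D_1$, described by the exterior conformal mappings of $D_1$ and $D_2$:
\begin{equation}\label{conf}
\Phi_j(w)=b_jw+\sum_{n\geq1}\frac{a_{j,n}}{w^{nm-1}},\qquad a_{j,n}\in\R,\quad b_1=1,\quad b_2=b .
\end{equation}
For $m\geq3$ let $b_m^*$ be the root in $(0,1)$ of $1+b^m=\frac m2(1-b^2)$. The local picture is due to de la Hoz, Hmidi, Mateu and Verdera.

\begin{theorem}[\cite{HHMV}]\label{local}
For $m\geq3$ and $b\in(0,b_m^*)$, a curve of $m$-fold V-states bifurcates from the annulus $\mathbb A_b=\{b<|z|<1\}$ at each of the angular velocities
\[
\Omega^\pm=\frac{1-b^2}{4}\pm\frac1{2m}\sqrt{\Big(\frac{m(1-b^2)}2-1\Big)^2-b^{2m}} .
\]
\end{theorem}

The computations in \cite{HHMV} led to a conjecture with two scenarios, recalled in the introduction of \cite{HR}. If $\Omega^+$ and $\Omega^-$ are close, the two curves should join. If they are far apart, each curve should end at a V-state with corners of angle $\pi/2$. Hmidi and Mateu \cite{HM} proved that no bifurcation occurs at $b=b_m^*$. Hmidi and Renault \cite{HR} then confirmed the first scenario in a perturbative regime: for each $m\geq3$ a loop forms when $b$ lies in some interval $(b_m,b_m^*)$, whose length is not estimated. The later paper \cite{WXZ} concerns degenerate two-fold bifurcation. The global organization of the doubly connected branches and their singular limits are listed as open in \cite[Section 8.3]{H}.

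Our purpose is to treat the whole range $0<b<b_m^*$. Fix $\alpha\in(0,1)$. Let $\mathcal V$ consist of the two points $P^\pm=(\Omega^\pm,\mathbb A_b)$ and of all non-annular V-states $(\Omega,D)$ of class $C^{1+\alpha}$ and of the form \eqref{conf}. The topology is that of $\R\times C^{1+\alpha}$ for $(\Omega,\Phi_1,\Phi_2)$. The \emph{branch} $\cC^\pm$ is the connected component of $P^\pm$ in $\mathcal V$.

A V-state, with no regularity assumed, is called \emph{singular} if the set
\[
Z=\{z\in\partial D:\ \nabla\Psi(z)=0\}
\]
is not empty. Convergence to a singular V-state means convergence of $\Omega$, of $\one_D$ in $L^1$, and of $\partial D$ in the Hausdorff distance. A \emph{right-angle corner} is a point near which $\partial D$ consists either of two $C^1$ arcs issuing from that point at a right angle, or of four such arcs forming a right-angled cross.

\begin{theorem}\label{main}
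There are absolute constants $c_0\in(0,1)$ and $m_0$ such that the following holds for all $m\geq3$ and $b\in(0,b_m^*)$.
\begin{enumerate}
\item Exactly one of two cases occurs.
\begin{itemize}
\item[(L)] $\cC^+=\cC^-$, and this set contains a Jordan curve through $P^+$ and $P^-$.
\item[(S)] $\cC^+$ and $\cC^-$ are disjoint, and each of them contains a sequence converging to a singular V-state.
\end{itemize}
\item For every singular limit of $\cC^\pm$, each point of $Z\setminus\{0\}$ lies on a symmetry axis and is a right-angle corner. If $m\geq m_0$, then $0\notin\partial D$, so that $Z$ is a finite, nonempty set of right-angle corners.
\item If $b>b_m^*-c_0/m$, then \textup{(L)} occurs and $\cC^+$ is compact.
\item If $b\leq1-4/m$, then \textup{(S)} occurs.
\end{enumerate}
\end{theorem}

Assertion (3) contains the loop theorem of \cite{HR} and makes it uniform in $m$. Let $b_m\ge0$ be the least number such that (L) holds on $(b_m,b_m^*)$. Since $b_m^*<1-1/m$, assertions (3) and (4) give
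\[
\frac{c_0}{m}\leq b_m^*-b_m\leq\frac3m\qquad\text{for all }m\geq3 .
\]
Assertions (2) and (4) establish the second scenario for $m\geq m_0$. To our knowledge they provide the first singular doubly connected V-states.

Some questions remain open. We do not prove that a single value of $b$ separates (L) from (S), and we do not compute $c_0$ or $m_0$. Assertion (4) is empty for $m=3,4$. For $m<m_0$ we do not exclude that the singular limit has its hole pinched at the origin.

Let us describe the proof. The main object is $u=\partial_\theta\Psi$. Along both branches it keeps a fixed sign between two consecutive symmetry axes, because the two interfaces oscillate in opposite phase. The use of such a nodal property, and the analytic framework, come from \cite{HMW}. A similar nodal argument for two-layer water waves appears in \cite{FMW}, together with small loops. Here we describe the interfaces as graphs over the radius. They are then allowed to overhang, and they can only degenerate on the axes or at the origin.

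At a degenerate point we isolate a harmonic quadratic part of $\Psi$ with a logarithmically large coefficient. This idea is due to Andersson, Shahgholian and Weiss \cite{ASW}; see also \cite{WZZ}. The sign of $u$ makes that coefficient essentially monotone, so no Lipschitz bound is needed. A parity argument in the tradition of \cite{R} then gives (1). Assertion (4) follows from an explicit barrier for the ratio of the amplitudes of the two interfaces. Bounds of order $1/m$ for simply connected V-states were obtained earlier, by other means, by Park \cite{P}. For (3) we let $m\to\infty$ in logarithmic polar coordinates, which are also used in \cite{HTZ}. The limit is a straight layer of uniform vorticity, whose steady deformations were computed in \cite{SS}. We show that it has no small monotone deformation at the degenerate thickness.

Section \ref{prelim} sets up the equations and the nodal property. Section \ref{apriori} contains the a priori estimates, and Section \ref{limits} describes the limiting V-states. Section \ref{layer} is devoted to the vortex layer. Theorem \ref{main} is proved in Section \ref{proof}.

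\section{Background and preliminaries}\label{prelim}

We identify $\R^2$ with $\C$ and use polar coordinates $(r,\theta)$. The unit circle is $\T$, the disc $\{|z|<r\}$ is $B_r$, and $\capa$ is logarithmic capacity. Put
\[
\Sigma=\{r>0,\ 0<\theta<\pi/m\}.
\]
All our domains are invariant under the reflections in the two sides of $\Sigma$. The ray $\theta=\pi/(2m)$ is called the bisector. Unless stated otherwise, $c$ and $C$ are positive absolute constants.

\subsection{Boundary equations}
Let $X$ be the space of $f=(f_1,f_2)\in C^{1+\alpha}(\T)^2$ with $f_j=\sum_{n\geq1}a_{j,n}\bar w^{nm-1}$ and $a_{j,n}\in\R$. Let $Y$ be the space of pairs of real $C^\alpha$ functions whose Fourier series contain only the terms $\Im\bar w^{nm}$, $n\geq1$. Set $\Phi_j=b_jw+f_j$.

Let $\cU_b\subset\R\times X$ be the open set of $(\Omega,f)$ such that each $\Phi_j$ is injective on $\T$ with nonvanishing derivative, and the curves $\Gamma_j=\Phi_j(\T)$ bound domains with $\overline{D_2}\subset D_1$. Then $\Phi_j$ is the exterior conformal mapping of $D_j$, and $\capa \overline{D_j}=b_j$. By symmetry $0\in D_2$. Moreover $\Phi_j$ maps the arc $\T\cap\Sigma$ onto $\Gamma_j\cap\Sigma$, and its endpoints into the corresponding sides of $\Sigma$.

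As in \cite{HHMV,HR}, define
\[
W_j=-4(\partial_z\Psi)\circ\Phi_j=2\Omega\overline{\Phi_j}+\sum_{k=1}^2\frac{(-1)^{k-1}}{2\pi i}\int_\T\frac{\overline{\Phi_k(\tau)}-\overline{\Phi_j}}{\Phi_k(\tau)-\Phi_j}\,\Phi_k'(\tau)\,d\tau
\]
and $G=(G_1,G_2)$, where $G_j(\Omega,f)=\Im(W_j\,w\,\Phi_j')$. Since $G_j=2\frac{d}{d\sigma}\Psi(\Phi_j(e^{i\sigma}))$, the V-states are the zeros of $G$. We write $\kappa_j$ for the value of $\Psi$ on $\Gamma_j$.

By a theorem of Lanza de Cristoforis and Preciso \cite{LP}, see \cite[Section 2.2]{HMW}, the operator
\[
g\mapsto\int_\T\frac{g(\tau)-g(w)}{\Phi(\tau)-\Phi(w)}\Phi'(\tau)\,d\tau
\]
is bounded on $C^{1+\alpha}(\T)$ and depends real-analytically on the $C^{1+\alpha}$ embedding $\Phi$. The terms with $k\ne j$ have nonsingular kernels. Hence $W_j:\cU_b\to C^{1+\alpha}(\T)$ and $G:\cU_b\to Y$ are real-analytic, also jointly with $b$.

\begin{lemma}\label{fred}
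If $G(\Omega,f)=0$ and $\nabla\Psi\neq0$ on $\partial D$, then $\partial_fG(\Omega,f)$ is Fredholm of index zero.
\end{lemma}

\begin{proof}
The variation of $W_j$ lies in $C^{1+\alpha}$, so it contributes a compact operator into $C^\alpha$. The remaining term is $g\mapsto (W_jw\Phi_j')\,\Im(g_j'/\Phi_j')$, where the first factor is real and does not vanish. The function $g_j'/\Phi_j'$ is holomorphic outside the unit disc and vanishes at infinity. By Privalov's theorem such a function can be recovered in $C^\alpha$ from any prescribed imaginary part with the symmetries of $Y$. So this term is an isomorphism from $X$ onto $Y$.
\end{proof}

\subsection{The local branches}\label{locsec}
By \cite{HHMV,HM}, the operator $\partial_fG(\Omega,0)$ acts on the coefficients $(a_{1,n},a_{2,n})$ through the matrix $M_{nm}$, where
\[
M_k=\begin{pmatrix}k(1-b^2-2\Omega)-1&b^{k+1}\\-b^k&b(1-2k\Omega)\end{pmatrix}.
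\]
The roots of $\det M_m$ are $\Omega^\pm$. They satisfy
\begin{equation}\label{roots}
\Omega^++\Omega^-=\tfrac12(1-b^2),\qquad(2m\Omega^+-1)(2m\Omega^--1)=b^{2m},\qquad 2m\Omega^\pm>1 .
\end{equation}
Let $\ell(\Omega,f)=a_{1,1}$. Theorem \ref{local} is proved by the Crandall--Rabinowitz theorem \cite{CR}, which gives the following precise form. Near $P^\pm$, the zeros of $G$ with $f\ne0$ are the points with $t\neq0$ of a smooth curve $\gamma^\pm(t)$ such that $\gamma^\pm(0)=P^\pm$, $\ell(\gamma^\pm(t))=t$, and
\begin{equation}\label{kernel}
f=t\,(v_1,v_2)\,\bar w^{m-1}+o(t),\qquad v_1=1,\quad v_2=-\frac{b^{m-1}}{2m\Omega^\pm-1}<0 .
\end{equation}
For small $t\neq0$, the restriction of $DG(\gamma^\pm(t))$ to $\ker\ell$ is an isomorphism onto $Y$.

Let $\cR$ be the rotation of the patch by $\pi/m$. It is an involution that preserves the zeros of $G$ and changes the sign of $\ell$. Thus $\cR\gamma^\pm(t)=\gamma^\pm(-t)$.

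We shall also use the following result.

\begin{theorem}[\cite{HM}]\label{HMthm}
Let $m\geq3$ and $b=b_m^*$. In some neighborhood of $(\frac{1-b^2}4,0)$ in $\R\times X$, every zero of $G$ has $f=0$.
\end{theorem}

\subsection{Monotone V-states}
Let $\nu$ be the outer normal of $D$ and let $u=\partial_\theta\Psi$. The function $u$ is continuous, harmonic off $\partial D$, and vanishes on $\partial\Sigma$ and at infinity. A zero of $G$ is called \emph{monotone} if
\[
\partial_\nu\Psi>0\ \text{ on }\partial D\qquad\text{and}\qquad u>0\ \text{ in }\Sigma .
\]
We denote the set of monotone V-states by $\cM_b$. For such a state $\nu=\nabla\Psi/|\nabla\Psi|$, and differentiating \eqref{Psi} gives
\begin{equation}\label{equ}
-\Delta u=\frac{u}{|\nabla\Psi|}\,|dz|\Big|_{\partial D}.
\end{equation}
In particular $u$ is superharmonic in $\Sigma$. We shall use Hopf's lemma in the following form: near any point of $\partial\Sigma\setminus\{0\}$, a positive superharmonic function in $\Sigma$ is bounded below by a positive multiple of $\dist(\cdot,\partial\Sigma)$.

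\begin{lemma}\label{open}
The set $\cM_b$ is open in $G^{-1}(0)$. If $b<b_m^*$, then $\gamma^\pm(t)\in\cM_b$ for small $t>0$.
\end{lemma}

\begin{proof}
The condition $\partial_\nu\Psi>0$ is open. The functions $U_j(\sigma)=u(\Phi_j(e^{i\sigma}))=\frac12\Im(\Phi_jW_j)$ depend analytically on $(\Omega,f)$ in $C^1([0,\pi/m])$ and vanish at both endpoints. By the maximum principle, $u>0$ in $\Sigma$ as soon as $U_1,U_2>0$ on $(0,\pi/m)$. For a monotone V-state, $U_j'\ne0$ at the endpoints by Hopf's lemma, because $\Gamma_j$ meets the sides of $\Sigma$ orthogonally. This proves openness.

At $P^\pm$ we have $\Psi_r(1)=\Omega^\mp>0$ and $\Psi_r(b)=-b\Omega^\pm<0$. So $\partial_\nu\Psi>0$ nearby. Along $\gamma^\pm$, the quotient $U_j/t$ converges in $C^1$ as $t\to0$. Differentiating $\Psi(\Phi_j(e^{i\sigma}))=\kappa_j$ in $\sigma$ shows that its limit is $mv_j\Psi_r(b_j)\sin m\sigma$. Both coefficients are positive by \eqref{kernel}.
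\end{proof}

\begin{lemma}\label{geom}
For a monotone V-state there are radii $0<r_1<r_2<r_3<r_4$ and a continuous function $\Theta:(0,\infty)\to[0,\pi/m]$, equal to $0$ outside $(r_1,r_4)$ and to $\pi/m$ on $[r_2,r_3]$, such that
\[
D\cap\Sigma=\{0<\theta<\Theta(r)\}.
\]
The arcs $\Gamma_1\cap\overline\Sigma$ and $\Gamma_2\cap\overline\Sigma$ are the graphs of $\Theta$ over $I_1=[r_3,r_4]$ and $I_2=[r_1,r_2]$ respectively. Moreover $\ell>0$ and
\begin{equation}\label{basic}
r_1\leq b\leq r_2\leq4^{1/m}b,\quad r_3\leq1\leq r_4\leq4^{1/m},\quad|D_2|\leq\pi b^2,\quad0<2\Omega<\frac{|D|}{|D_1|}.
\end{equation}
\end{lemma}

\begin{proof}
On $\partial D\cap\Sigma$ the angular component of $\nu$ is positive. Hence $|\Phi_1(e^{i\sigma})|$ is strictly decreasing and $|\Phi_2(e^{i\sigma})|$ is strictly increasing on $[0,\pi/m]$, and $D$ lies on the side of smaller $\theta$. The side $\theta=\pi/m$ meets $\Gamma_2$ only at radius $r_2$ and $\Gamma_1$ only at radius $r_3$, so $r_2<r_3$. This gives the description of $D$. The number $\ell$ is the coefficient of $\cos m\sigma$ in the decreasing function $\log|\Phi_1(e^{i\sigma})|$, so it is positive.

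Monotonicity of capacity gives $r_1\le b\le r_2$ and $r_3\le1\le r_4$. The image of $\overline{D_j}$ under $z\mapsto z^m$ is a continuum of capacity $b_j^m$ containing $0$. By Koebe's theorem it lies in $\{|z|\le4b_j^m\}$. The bound on $|D_2|$ is the area theorem. Finally, the integrals of $\partial_\nu\Psi$ over $\Gamma_2$ and $\Gamma_1$ are $2\Omega|D_2|$ and $|D|-2\Omega|D_1|$.
\end{proof}

\section{A priori estimates}\label{apriori}

\subsection{A lower bound for the speed}
Fix a smooth cutoff $0\le\chi_0\le1$ supported in $B_1$ and equal to $1$ on $B_{1/2}$.

\begin{lemma}\label{hardy}
Consider a monotone V-state and a point $z_0\in\Gamma_j$ on the bisector. Put $\rho=|z_0|/(2m)$ and $\chi=\chi_0((\cdot-z_0)/\rho)$. Then
\[
\max_{\Gamma_j}|\nabla\Psi|\geq c\rho\qquad\text{and}\qquad\int_{\Gamma_j}\chi^2|\nabla\Psi|\,|dz|\geq c\rho^2 .
\]
\end{lemma}

\begin{proof}
The function $\chi$ has compact support in $\Sigma$, and $u\in H^1_{\rm loc}$ is continuous and positive there. Testing \eqref{equ} with $\chi^2/u$ gives
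\[
\int_{\partial D}\frac{\chi^2}{|\nabla\Psi|}\,|dz|=\int\Big(|\nabla\chi|^2-\Big|\nabla\chi-\frac\chi u\nabla u\Big|^2\Big)\leq C .
\]
The curve $\Gamma_j$ joins $z_0$ to $\partial\Sigma$, so $\int_{\Gamma_j}\chi^2|dz|\geq\rho/2$. The first bound follows at once, and the second follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Estimates on the symmetry axes}
We measure the amplitudes of the interfaces by
\[
\delta_j=\int_{I_j}t\,dt\quad(j=1,2),\qquad\delta_*=\int_{I_2}\Big(\frac t{r_2}\Big)^mt\,dt\leq\min\Big(\delta_2,\frac{r_2^2}m\Big).
\]

\begin{lemma}\label{axes}
Let $m\geq5$ and consider a monotone V-state.
\begin{enumerate}
\item If $m\log(r_2/r_1)\geq3/2$, or if $\delta_1\leq\delta_2/4$, then $m\Omega\leq1.76$.
\item In all cases,
\[
\frac m2(1-b^2)\leq m\Omega+m\delta_1+0.59+0.7\Big(\frac{r_2}{r_3}\Big)^m\frac{\delta_*}{\delta_1}.
\]
\end{enumerate}
\end{lemma}

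\begin{proof}
Put $\phi=m\Theta$ and $q(r,t)=(\min(r,t)/\max(r,t))^m$, and let
\[
S(q,\phi)=\frac1\pi\sum_{n\geq1}\frac{q^n\sin n\phi}{n^2}.
\]
Write $\bar\psi$ for the angular mean of $\psi$. The Fourier expansion of the logarithmic kernel gives
\begin{equation}\label{rays}
\begin{gathered}
\bar\psi(r)=\frac1\pi\int_0^\infty\log\max(r,t)\,\phi(t)\,t\,dt,\\
\bar\psi(r)-\psi(r,0)=\frac1m\int_{I_1\cup I_2}S\big(q(r,t),\phi(t)\big)\,t\,dt,\\
\psi(r,\tfrac\pi m)-\bar\psi(r)=\frac1m\int_{I_1\cup I_2}S\big(q(r,t),\pi-\phi(t)\big)\,t\,dt .
\end{gathered}
\end{equation}
For $\phi\in[0,\pi]$ we have $\pi q\,\partial_qS=\arg(1-qe^{-i\phi})\in[0,\arcsin q]$. The function $\arcsin q/q$ is increasing, with integral $\frac\pi2\log2$ over $[0,1]$. Also $S(1,\phi)+S(1,\pi-\phi)$ has derivative $\frac1\pi\log\cot\frac\phi2$. Its maximum is therefore attained at $\pi/2$ and equals $2/\pi$ times Catalan's constant $0.9159\dots$. Thus, for $q,q'\in[0,1]$,
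\begin{equation}\label{Sbounds}
0\leq S(q,\phi)\leq\tfrac{\log2}2\,q\le0.347\,q,\qquad S(q,\phi)+S(q',\pi-\phi)\leq0.59 .
\end{equation}

(1) For $r\in I_2$ we have $\Psi(r_1,0)=\kappa_2\leq\Psi(r,\pi/m)$. Since $\phi\le\pi$, and $\phi=0$ below $r_1$, this yields
\begin{equation}\label{inner}
\Omega\int_{r_1}^rt\,dt\leq\int_{r_1}^r\log\frac rt\,t\,dt+\big[\bar\psi(r_1)-\psi(r_1,0)\big]+\big[\psi(r,\tfrac\pi m)-\bar\psi(r)\big].
\end{equation}
Put $s=m\log(r/r_1)$ and $\epsilon=2/m\le2/5$, and substitute $t=r_1e^{\tau/m}$. The first term on the right is at most $\frac s{2m}\int_{r_1}^rt\,dt$, because $s-\tau$ decreases in $\tau$ while the weight $e^{\epsilon\tau}$ increases.

Suppose that $m\log(r_2/r_1)\geq3/2$, and take $s=3/2$. We use the first bound in \eqref{Sbounds} on all of $[r_1,\infty)$, together with $\int_0^se^{\epsilon(\tau-s/2)}d\tau\geq s$. We get
\[
m\Omega\leq\frac s2+\frac{0.347}{s}F(\epsilon),\qquad F(\epsilon)=\int_0^\infty\big(e^{-\tau}+e^{-|s-\tau|}\big)e^{\epsilon(\tau-s/2)}d\tau .
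\]
The function $F$ is convex, $F(0)<3$, and
\[
F(2/5)=e^{-0.3}\Big[\tfrac53(1+e^{0.6})+\tfrac57(e^{0.6}-e^{-1.5})\Big]<4.34 .
\]
Hence $m\Omega\leq0.75+0.347\cdot4.34/1.5<1.76$.

Suppose now that $m\log(r_2/r_1)<3/2$ and $\delta_1\le\delta_2/4$. Take $r=r_2$ in \eqref{inner}, and use the second bound in \eqref{Sbounds} on $I_2$ and the first on $I_1$. This gives $m\Omega\leq0.75+0.59+0.7\,\delta_1/\delta_2<1.76$.

(2) From $\Psi(r_4,0)=\Psi(r_3,\pi/m)$, \eqref{rays} and \eqref{Sbounds} we obtain
\[
\bar\psi(r_4)-\bar\psi(r_3)-\Omega\delta_1\leq\frac1m\Big(0.59\,\delta_1+0.7\Big(\frac{r_2}{r_3}\Big)^m\delta_*\Big).
\]
For $r\in I_1$, \eqref{basic} gives
\[
\frac{\bar\psi'(r)}r=\frac{|D\cap B_r|}{2\pi r^2}\geq\frac{r_3^2-b^2}{2r_4^2}=\frac12-\frac{2\delta_1+b^2}{2r_4^2}\geq\frac{1-b^2}2-\delta_1 .
\]
Integrate against $r\,dr$ over $I_1$ and divide by $\delta_1$.
\end{proof}

\section{Limiting V-states}\label{limits}

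\subsection{Compactness}

\begin{proposition}\label{compact}
Fix $m\geq3$. Let $b^{(n)}\to b\in(0,1)$ and $(\Omega_n,f_n)\in\cM_{b^{(n)}}$. Along a subsequence, one of the following holds.
\begin{enumerate}
\item[(a)] $(\Omega_n,f_n)$ converges in $\R\times X$ to a point of $\cM_b$.
\item[(b)] $(\Omega_n,f_n)$ converges in $\R\times X$ to a point $(\Omega,0)$ at which $\det M_m=0$.
\item[(c)] The V-states converge to a singular V-state. The limit has $0\le\Omega\le1/2$, and $u$ is positive and superharmonic in $\Sigma$. It is described by a continuous function $\Theta$ as in Lemma \ref{geom}, with $0\leq r_1<r_2\leq r_3<r_4$. Each point of $Z\setminus\{0\}$ lies on a symmetry axis and is a right-angle corner.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{basic}, $\Omega_n$ and the domains are bounded. So we may assume that $\Omega_n$, $\kappa_j^n$ and $r_i^n$ converge, that $\one_{D_n}\rightharpoonup\omega$ weakly, and that $\Psi_n\to\Psi$ in $C^{1+\beta}_{\rm loc}$ for all $\beta<1$. The limit $u$ is nonnegative and superharmonic in $\Sigma$. Thus $u\equiv0$ or $u>0$ in $\Sigma$.

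\emph{Step 1: the case $u\equiv0$.} Now $\Psi$ and $\omega$ are radial, and $\Psi=\kappa_j$ on $I_j$. For each $j$, either $I_j=\{b_j\}$ and $\Psi_r(b_j)\neq0$, or $\Psi_r\equiv0$ on $I_j$. In the second case, Lemma \ref{hardy} shows that all the points where $\Gamma_j^n$ meets the bisector tend to the origin. This is impossible for $j=1$, since $r_3\geq b$. So $I_1=\{1\}$ and $\Psi_r(1)\ne0$.

If the second case held for $j=2$, then $r_1=0$, and for each $\varepsilon>0$ we would eventually have $\Theta_n>\pi/(2m)$ on $(\varepsilon,r_2^n]$. Being radial, $\omega$ would equal $1$ in $B_{r_2}$, and hence in $B_1$. As $\Psi$ is constant in $B_{r_2}$, this forces $\Omega=1/2$ and $\Psi_r(1)=0$, a contradiction. So the limit is $\mathbb A_b$, and $\nabla\Psi\neq0$ on its boundary.

\emph{Step 2: the case $u>0$.} For $r>0$, the equation $\Psi(r,\theta)=\kappa_j$ has at most one solution $\theta\in[0,\pi/m]$. If $t_n\in I_j^n$ and $t_n\to r$, then every cluster value of $\Theta_n(t_n)$ is a solution. Hence $\Theta_n$ converges locally uniformly on $(0,\infty)$ to a continuous function $\Theta$, with the same endpoint values. In particular $r_1<r_2$ and $r_3<r_4$. The curves $\Gamma_j^n$ converge in the Hausdorff distance to the symmetrized closed graphs $\Gamma_j$ of $\Theta$ over $I_j$, on which $\Psi=\kappa_j$. Also $\one_{D_n}\to\one_D$ in $L^1$, where
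\[
D=\big\{\dist(\theta,\tfrac{2\pi}m\Z)<\Theta(r)\big\}\cup\{r_2<r<r_3\}.
\]
Let $Z$ be the set of zeros of $\nabla\Psi$ on $\Gamma_1\cup\Gamma_2$. It lies on the axes, since $u>0$ in $\Sigma$. We note three ways in which it can be nonempty.
\begin{itemize}
\item If $r_1=0$, then $0\in Z$ by symmetry.
\item We have $\Psi(\cdot,0)\leq\kappa_j\leq\Psi(\cdot,\pi/m)$ on $I_j$. So an interior point of $I_j$ where $\Theta\in\{0,\pi/m\}$ gives a point of $Z$.
\item We have $\Psi_r(r_2,\pi/m)\leq0\leq\Psi_r(r_3,\pi/m)$. So $r_2=r_3$ gives a point of $Z$.
\end{itemize}
Proposition \ref{corner} below shows that the points of $Z\setminus\{0\}$ are isolated right-angle corners. In particular $\partial D=\Gamma_1\cup\Gamma_2$, and (c) holds if $Z\neq\emptyset$. If $Z=\emptyset$, then $\Gamma_1$ and $\Gamma_2$ are disjoint Jordan curves.

\emph{Step 3: regular limits.} In the remaining cases $\Gamma_1,\Gamma_2$ are disjoint Jordan curves on which $\nabla\Psi\ne0$. By the implicit function theorem, $\Gamma_j^n\to\Gamma_j$ in $C^{1+\beta}$ for all $\beta<1$. By the Kellogg--Warschawski theorem \cite{W}, \cite[Chapter 3]{Po}, the conformal mappings are bounded in $C^{1+\beta}(\T)$ for some $\beta>\alpha$. So they converge in $C^{1+\alpha}$ to the conformal mappings of the limit. We obtain a zero $(\Omega,f)\in\cU_b$ of $G$ with $\partial_\nu\Psi>0$. If $u>0$ in $\Sigma$, this is (a).

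If $u\equiv0$, then $f=0$ and $\partial_fG(\Omega,0)f_n=o(\|f_n\|)$. By Lemma \ref{fred}, a subsequence of $f_n/\|f_n\|$ converges to a nonzero element $g$ of the kernel. Since $|\Phi_j^n|$ is monotone in $\sigma\in[0,\pi/m]$, so is $\Re(\bar wg_j)$. A nonconstant monotone function on this interval has a nonzero coefficient of $\cos m\sigma$. So $M_m$ has a nontrivial kernel, which is (b).
\end{proof}

\subsection{Corners}

\begin{proposition}\label{corner}
In Step 2 above, every $z_0\in Z\setminus\{0\}$ is an isolated point of $Z$. Near $z_0$, the set $\Gamma_1\cup\Gamma_2$ consists of two or four $C^1$ arcs, symmetric about the axis through $z_0$ and making the angle $\pi/4$ with it.
\end{proposition}

\begin{proof}
Here constants may depend on $z_0$. Let $r_0=|z_0|$ and $\xi=\log(r/r_0)$. By symmetry there are two cases.
\begin{itemize}
\item If $z_0$ lies on $\theta=0$, put $\eta=\theta$, $V=\Psi-\Psi(z_0)$, $\Upsilon=\Theta$ and $\lambda=2\Omega$.
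\item If $z_0$ lies on $\theta=\pi/m$, put $\eta=\pi/m-\theta$, $V=\Psi(z_0)-\Psi$, $\Upsilon=\pi/m-\Theta$ and $\lambda=1-2\Omega$.
\end{itemize}
In both cases $\lambda\geq0$ and $\Upsilon(0)=0$. The function $V$ is even in $\eta$ and vanishes at $0$ together with its gradient. In the conformal variable $z=\xi+i\eta$, on $Q=(-1,1)\times(-\pi/m,\pi/m)$,
\[
\Delta V=g:=r_0^2e^{2\xi}\big(\one_{\{|\eta|<\Upsilon(\xi)\}}-\lambda\big).
\]
By Hopf's lemma,
\begin{equation}\label{hopf}
V_\eta=u\geq c\eta\qquad\text{for }\eta>0\text{ and }z\text{ near }0 .
\end{equation}
Call one of the sides $\pm\xi>0$ \emph{active} if, near $\xi=0$, its radii belong to $I_1$ or $I_2$. At least one side is active. Near $z_0$, the set $\Gamma_1\cup\Gamma_2$ consists of $z_0$ and the graphs $\eta=\pm\Upsilon(\xi)$ over the active sides, and $V=0$ on it.

Up to a harmonic function that is $O(|z|^2)$, $V$ equals
\[
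\frac1{2\pi}\int_Q\Big(\log\Big|1-\frac z\zeta\Big|+\Re\frac z\zeta\Big)g(\zeta)\,dA(\zeta).
\]
For $|\zeta|>2|z|$ the kernel is $-\frac12\Re(z/\zeta)^2+O(|z/\zeta|^3)$. Given $R\ge1$, split the integral at $|\zeta|=2R\rho$ and use the evenness of $g$. As $\rho\to0$ we obtain
\begin{equation}\label{blow}
\rho^{-2}V(\rho z)=T(\rho)(\eta^2-\xi^2)+O(1)\quad\text{in }C^{3/2}(B_R),
\end{equation}
where
\[
T(\rho)=\frac1{4\pi}\int_{Q\cap\{|\Re\zeta|>\rho\}}g(\zeta)\,\Re\zeta^{-2}\,dA(\zeta).
\]
We could replace $\{|\zeta|>2R\rho\}$ by $\{|\Re\zeta|>\rho\}$ because $|\zeta|^{-2}$ has bounded integral over their symmetric difference. Since $\int_{-a}^a\Re(\xi+i\eta)^{-2}d\eta=2a/(\xi^2+a^2)$,
\begin{equation}\label{T}
T(\rho)=\frac{r_0^2}{2\pi}\int_{\rho<|\xi|<1}\frac{\Upsilon(\xi)}{\xi^2+\Upsilon(\xi)^2}\,d\xi+O(1).
\end{equation}

We claim that $T(\rho)\to+\infty$. Otherwise the integral in \eqref{T} converges at $0$, so $T$ is bounded and $V=O(|z|^2)$. Take an active side, say $\xi>0$. By \eqref{hopf}, $c\Upsilon^2/2\leq-V(\xi,0)\leq C\xi^2$. So $\Upsilon\leq C\xi$, and therefore $\int_0^1\Upsilon\xi^{-2}d\xi<\infty$. It follows that $\Upsilon(\rho\,\cdot)/\rho\to0$ in $L^1_{\rm loc}(0,\infty)$. By \eqref{blow}, along a sequence $\rho\to0$ the functions $\rho^{-2}V(\rho z)$ converge in $C^1_{\rm loc}$ to some $V_0$. In the half-plane $\xi>0$ this limit satisfies
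\[
\Delta V_0=-\lambda r_0^2\leq0,\qquad V_0(\xi,0)=0,\qquad V_0\geq c\eta^2/2 .
\]
This contradicts the strong minimum principle and proves the claim.

Taking $\rho=|z|$ in \eqref{blow} now gives
\[
V=T(|z|)\big(\eta^2-\xi^2+o(|z|^2)\big),\qquad\nabla V=2T(|z|)\big((-\xi,\eta)+o(|z|)\big).
\]
So $z_0$ is isolated in $Z$. On each active side, $\Upsilon\sim|\xi|$ and $\Upsilon'=-V_\xi/V_\eta\to\operatorname{sgn}\xi$.
\end{proof}

\subsection{No pinching at the origin}

\begin{proposition}\label{pinch}
There is an absolute constant $m_0$ such that $r_1>0$ in case \textup{(c)} of Proposition \ref{compact} whenever $m\geq m_0$.
\end{proposition}

\begin{proof}
Let $m\geq8$ and suppose that $r_1^n\to0$. Since $r_2\geq b$, Lemma \ref{axes}(1) gives $\Omega\leq1.76/m<1/4$. Also $\Psi(0)=\kappa_2$. Let $z_n$ be the point of $\Gamma_2^n$ on the bisector that is farthest from the origin.

Suppose that $z_n\to0$ along a subsequence. Then $\Theta\geq\pi/(2m)$ on $(0,r_2)$, so the angular mean of $\Delta\Psi$ is at least $\frac12-2\Omega>0$ there. Thus the mean of $\Psi$ over $|z|=r_2$ exceeds $\kappa_2$. This is impossible, because $\Psi\leq\Psi(r_2,\pi/m)=\kappa_2$ on that circle. Hence $\rho_n=|z_n|/(2m)$ is bounded away from zero.

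In the sector $0<\theta<2\pi/m$ consider
\[
H_n=\frac{\Omega_n}2r^2\Big(\frac{\cos(2\theta-2\pi/m)}{\cos(2\pi/m)}-1\Big).
\]
It satisfies $\Delta H_n=-2\Omega_n$ and $0\leq H_n\leq C\Omega_nr^2/m^2$. The hole $D_2^n$ meets the sides of this sector only for $r<r_1^n$, where $|\Psi_n-\kappa_2^n|\leq\varepsilon_n\to0$. By the maximum principle, $0\leq\Psi_n-\kappa_2^n\leq H_n+\varepsilon_n$ in the part of $D_2^n$ inside the sector. Let $\chi$ be the cutoff of Lemma \ref{hardy} at $z_n$. Green's formula gives
\[
c\rho_n^2\leq\int_{\Gamma_2^n}\chi^2|\nabla\Psi_n|\,|dz|=\int_{D_2^n}\big(2\Omega_n\chi^2+(\Psi_n-\kappa_2^n)\Delta(\chi^2)\big)\leq C(\Omega_n\rho_n^2+\varepsilon_n).
\]
So $\Omega$ is bounded below by a positive absolute constant. For large $m$ this contradicts $\Omega\le1.76/m$.
\end{proof}

\section{Expansion for the vortex layer}\label{layer}

\subsection{Rescaled equations}
Define the \emph{amplitude} of a monotone V-state by
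\[
A=m\log(r_2/r_1)+m\log(r_4/r_3).
\]
Put $x=m\theta\in\R/2\pi\Z$ and $y=m\log r$, and let $\widetilde D$ be the image of $D$. Summing the logarithmic kernel over the $m$ rotations, we find that $m^2\Psi$ equals, up to a constant,
\begin{equation}\label{scaled}
\widetilde\Psi(x,y)=-m\Omega\int_0^ye^{2y'/m}dy'+\int_{\widetilde D}K(x-x',y-y')\,e^{2y'/m}dx'dy',
\end{equation}
where $K(\xi,t)=\frac1{2\pi}\log|1-e^{t+i\xi}|$.

\begin{lemma}\label{small}
There is an absolute constant $A_0\in(0,1/2)$ with the following property. Let $m\geq3$ and $1\leq-m\log b\leq3$, and consider a monotone V-state with $A\leq A_0$. Then $m\Omega\leq C$ and $|\partial_y\widetilde\Psi|\geq c$ on the boundary, and each $\Gamma_j$ is a graph $y=y_j(x)$ with $\|y_j\|_{C^{3/2}}\leq C$.
\end{lemma}

\begin{proof}
By \eqref{basic}, $2\Omega<1-r_1^2/r_4^2\leq C/m$. So $\widetilde\Psi$ is bounded in $C^{3/2}$ on $|y|\le4$. The set $\widetilde D$ differs from the strip $m\log b<y<0$ by a set of area at most $2\pi A$, and $\nabla K\in L^{3/2}_{\rm loc}$. Hence, on $\Gamma_j$, the gradient $\nabla\widetilde\Psi$ is within $CA^{1/3}$ of a constant vector $(0,\mu_j)$. Since $|\nabla\widetilde\Psi|=mr|\nabla\Psi|$, Lemma \ref{hardy} gives $\max_{\Gamma_j}|\nabla\widetilde\Psi|\geq c$. For $A_0$ small, this bounds $|\mu_j|$ from below, and hence also $|\partial_y\widetilde\Psi|$ on $\Gamma_j$. The last assertion follows from the implicit function theorem.
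\end{proof}

Let $h_*=1.278\dots$ be the root of $h=1+e^{-h}$. The number $h_m=-m\log b_m^*$ solves $1+e^{-h}=\frac m2(1-e^{-2h/m})$. It therefore decreases from $h_3=3\log2$ to $h_*$ as $m\to\infty$.

By a \emph{degenerate layer} we mean a number $k\in[0,C]$ together with even, $2\pi$-periodic $C^{3/2}$ functions $y_2<y_1$ such that:
\begin{itemize}
\item $y_1$ is nonincreasing and $y_2$ is nondecreasing on $[0,\pi]$;
\item the function
\[
\Xi(x,y)=-ky+\int_{\{y_2<y'<y_1\}}K(x-x',y-y')\,dx'dy'
\]
is constant on each of the two graphs, and $|\Xi_y|\geq c$ there;
\item the sets $E_j=\{e^{y+ix}:y\leq y_j(x)\}\cup\{0\}$ have $\capa E_1=1$ and $\capa E_2=e^{-h_*}$.
\end{itemize}
Here $c$ and $C$ are the constants of Lemma \ref{small}. The amplitude $A$ of the layer is the sum of the oscillations of $y_1$ and $y_2$.

\subsection{Rigidity at the degenerate thickness}

\begin{proposition}\label{rigid}
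There is $A_\infty\in(0,A_0]$ such that no degenerate layer has $0<A\leq A_\infty$.
\end{proposition}

\begin{proof}
Consider a sequence of degenerate layers with $0<A\to0$. Let $\bar y_j$ be the mean of $y_j$, and set
\[
h=\bar y_1-\bar y_2,\quad q=e^{-h},\quad\eta_1=y_1-\bar y_1,\quad\eta_2=\bar y_2-y_2,\quad k_1=h-k,\quad k_2=k .
\]
Both $\eta_j$ are nonincreasing on $[0,\pi]$. Since $\log\capa E_j$ lies between the extreme values of $y_j$, we have $h=h_*+O(A)$.

\emph{Step 1: the slopes.} We have
\[
\Xi_x(x,y)=\sum_{j=1}^2(-1)^{j-1}\int_{-\pi}^\pi K\big(x-x',y-y_j(x')\big)\,y_j'(x')\,dx',
\]
and $|K(\xi,t)|\leq C(1+|\log|\xi||)$ for bounded $t$ and $|\xi|\le\pi$. Let $\mu=\max_j\|y_j'\|_\infty$. From $y_j'=-\Xi_x/\Xi_y$ and monotonicity we get $\mu\leq C\sum_j\|y_j'\|_{L^2}\leq C\sqrt{\mu A}$. Hence $\|\eta_j'\|_\infty\leq CA$.

\emph{Step 2: the equations.} Write $K=\frac t{4\pi}+L$, where
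\[
L(\xi,t)=\frac1{4\pi}\log(2\cosh t-2\cos\xi)=\frac{|t|}{4\pi}-\frac1{2\pi}\sum_{n\geq1}\frac{e^{-n|t|}}n\cos n\xi .
\]
The term $t/(4\pi)$ contributes $hy/2$ to $\Xi$, up to a constant. Now integrate $L$ in $y'$. For the contribution of the opposite interface use the series. For the contribution of the same interface, write $L(\xi,t)$ as $L(\xi,0)$ plus a remainder. The condition that $\Xi$ be constant on the $i$-th graph becomes, for $(i,j)=(1,2)$ and $(2,1)$,
\begin{equation}\label{layereq}
k_i\eta_i+\frac14\eta_i^2-\frac12\Lambda^{-1}\eta_i+\sum_{n\geq1}\frac{q^n}{2n^2}J_n(\eta_j)\,e^{-n\eta_i}\cos nx=N(\eta_i)+\text{const}.
\end{equation}
Here $\Lambda^{-1}\cos nx=n^{-1}\cos nx$, $J_n(\eta)=\frac1\pi\int_{-\pi}^\pi e^{-n\eta}\cos nx\,dx$, and
\[
N(\eta)(x)=\frac1{4\pi}\int_{-\pi}^\pi\int_0^{\eta(x)-\eta(x')}\log\Big(1+\frac{\sinh^2(t/2)}{\sin^2((x-x')/2)}\Big)dt\,dx'.
\]
By Step 1, $N(\eta_i)=O(A^3)$ uniformly. The inner integral is antisymmetric in $(x,x')$. For $\eta=\eta_i$, its product with $\cos x-\cos x'$ is nonnegative. Symmetrizing, we find
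\begin{equation}\label{Nsign}
\int_{-\pi}^\pi N(\eta_i)\cos x\,dx\geq0 .
\end{equation}
The linear part of \eqref{layereq} has $n$-th cosine coefficient
\begin{equation}\label{lin}
\Big(k_i-\frac1{2n}\Big)\hat\eta_{i,n}-\frac{q^n}{2n}\hat\eta_{j,n},
\end{equation}
and the nonlinear terms are $O(A^2)$ uniformly.

\emph{Step 3: first order.} Let $p_i=\hat\eta_{i,1}=\frac2\pi\int_0^\pi|\eta_i'|\sin x\,dx$. The function $|\eta_1'|+|\eta_2'|$ has integral $A$ over $[0,\pi]$ and is bounded by $CA$. So $p_1+p_2\geq cA$. By \eqref{lin},
\[
(2k_i-1)p_i=qp_j+O(A^2).
\]
Hence $p_1$ and $p_2$ are both comparable to $A$. Divide by $p_i$ and add the two relations:
\[
2h-2=q\Big(\frac{p_1}{p_2}+\frac{p_2}{p_1}\Big)+O(A).
\]
Since $h-1-q\to0$, we get $p_2/p_1\to1$, and then $k_i=\frac{1+q}2+o(1)$. Put $p=p_1$. For $n\geq2$, the symmetric matrices in \eqref{lin} have eigenvalues at least $\frac{1+2q-q^2}4-o(1)>\frac14$. Therefore
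\begin{equation}\label{L2}
\eta_i=p_i\cos x+O(A^2)\quad\text{in }L^2 .
\end{equation}

\emph{Step 4: second and third order.} Let $d_i=\hat\eta_{i,2}=O(A^2)$. By \eqref{L2}, for $n\geq3$ both $J_n(\eta_j)$ and the coefficient of $\cos x$ in $e^{-n\eta_i}\cos nx$ are $O(n^2e^{CnA}A^2)$. The coefficient of $\cos2x$ in that function is $O(ne^{CnA}A)$. So the terms with $n\geq3$ in \eqref{layereq} contribute $O(A^4)$ to the first mode and $O(A^3)$ to the second. Moreover
\[
J_1(\eta_j)=-p_j+\tfrac12p_jd_j-\tfrac18p_j^3+O(A^4),\qquad J_2(\eta_j)=-2d_j+p_j^2+O(A^3).
\]
The coefficient of $\cos2x$ in \eqref{layereq} gives
\[
\Big(k_i-\frac14\Big)d_i-\frac{q^2}4d_j+\Big(\frac18+\frac q4+\frac{q^2}8\Big)p^2=o(A^2).
\]
Hence $d_i=d+o(A^2)$, where
\[
d=-\frac{(1+q)^2}{2(1+2q-q^2)}\,p^2<0 .
\]
The coefficients of $\cos x$ in $\eta_i^2$, $e^{-\eta_i}\cos x$ and $e^{-2\eta_i}\cos2x$ are respectively
\[
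pd+o(A^3),\qquad1-\tfrac12d+\tfrac38p^2+o(A^2),\qquad-p+o(A).
\]
So the coefficient of $\cos x$ in \eqref{layereq}, together with \eqref{Nsign}, gives
\[
\Big(k_i-\frac12\Big)p_i-\frac q2p_j+\frac{(1+q)^2}4pd-\frac{2q+q^2}8p^3\geq o(A^3).
\]
Both cubic terms are negative. Divide by $p_i$, add the two inequalities, and use $p_1/p_2+p_2/p_1\geq2$. We obtain $h-1-e^{-h}\geq\frac q2p^2+o(A^2)$, and therefore
\begin{equation}\label{hbig}
h\geq h_*+cA^2 .
\end{equation}

\emph{Step 5: the capacities.} Let $\Phi$ be the exterior conformal mapping of $E_j$, and write
\[
\log\frac{\Phi(w)}w=\log\capa E_j+\sum_{n\geq1}g_nw^{-n}.
\]
On $w=e^{i\sigma}$ denote the sum by $\varrho+i\vartheta$. Then $\log\capa E_j+\varrho(\sigma)=y_j(\sigma+\vartheta(\sigma))$. Integrating against $(1+\vartheta')\,d\sigma$ gives
\[
\bar y_j=\log\capa E_j-\frac12\sum_{n\geq1}ng_n^2 .
\]
By Step 1, $\|\vartheta'\|_{L^2}=\|\varrho'\|_{L^2}\leq CA\|1+\vartheta'\|_{L^2}$. Thus $\sum n^2g_n^2=O(A^2)$ and $\|\vartheta\|_\infty=O(A)$. With \eqref{L2} this gives $|g_1|=p_j+O(A^2)$ and $\sum_{n\geq2}g_n^2=O(A^4)$. By the Cauchy--Schwarz inequality, $\sum_{n\ge1} ng_n^2=p_j^2+O(A^3)$. Consequently
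\[
h=h_*-\tfrac12(p_1^2-p_2^2)+O(A^3)=h_*+o(A^2),
\]
which contradicts \eqref{hbig}.
\end{proof}

\section{Proof of the main theorem}\label{proof}

Let $m\ge3$ and $b\in(0,b_m^*)$. Put $\cM^*=\cM_b\cup\{P^+,P^-\}$, and let $\cB^\pm$ be the connected component of $P^\pm$ in $\cM^*$.

\subsection{The alternative and the corners}
The set $\cM^*$ is closed in $\cU_b$. This follows from Proposition \ref{compact}: a limit in $\cU_b$ has a $C^1$ boundary that avoids the origin, so case (c) cannot occur.

The set $\cM^*$ is also locally path connected. Near $P^\pm$ it is the arc $\{\gamma^\pm(t):t\geq0\}$, by Lemma \ref{open} and because $\ell>0$ on $\cM_b$. Near a point of $\cM_b$ it coincides with $G^{-1}(0)$. By Lemma \ref{fred} and the Lyapunov--Schmidt reduction, it is then homeomorphic to a finite-dimensional real-analytic set, and such sets are locally triangulable \cite{L}.

So $\cB^\pm$ is open and closed in $\cM^*$, and path connected. The set $\cM^*\cup\cR\cM^*$ is open and closed in $\mathcal V$, and $\cM_b\cap\cR\cM_b=\emptyset$. Therefore
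\[
\cC^\pm=\cB^\pm\cup\cR\cB^\pm .
\]
Assertion (2) of Theorem \ref{main} now follows from Propositions \ref{compact}, \ref{corner} and \ref{pinch}.

\begin{lemma}\label{parity}
If $\cB^+$ or $\cB^-$ is compact, then $\cB^+=\cB^-$.
\end{lemma}

\begin{proof}
Suppose that $\cB^+$ is compact and does not contain $P^-$; the other case is identical. On $\cB^+$ the functional $\ell$ vanishes only at $P^+$. So for small $\tau>0$, the compact set $\mathcal K=\cB^+\cap\{\ell\geq\tau\}$ meets $\{\ell=\tau\}$ only at $\gamma^+(\tau)$. At that point $DG$ is invertible on $\ker\ell$, by Section \ref{locsec}.

Near $\mathcal K$, the map $G$ is a smooth Fredholm map of index one. By Smale's theorem \cite{S}, each point of $\mathcal K$ has a closed neighborhood on which $G$ is proper and has a closed, nowhere dense set of critical values. Cover $\mathcal K$ by the interiors of finitely many such neighborhoods, and call their union $O$. We take them so small that $\overline O\cap G^{-1}(0)\subset\cB^+$.

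Let $y$ be a sufficiently small regular value of $G|_O$. By properness, the set $G^{-1}(y)\cap\overline O\cap\{\ell\geq\tau\}$ is compact and contained in $O$. By properness and the inverse function theorem, it meets $\{\ell=\tau\}$ at exactly one point, and does so transversally. It is thus a compact one-dimensional manifold with a single boundary point, which is impossible.
\end{proof}

If $\cB^+=\cB^-$, there is a simple arc from $P^+$ to $P^-$ whose other points lie in $\cM_b$. Together with its image under $\cR$ it forms a Jordan curve, and (L) holds.

If $\cB^+\neq\cB^-$, then $\cC^+\cap\cC^-=\emptyset$, and neither $\cB^+$ nor $\cB^-$ is compact. Each of them contains a sequence with no subsequence converging in $\cM^*$. For such a sequence only case (c) of Proposition \ref{compact} is possible, so (S) holds. This proves assertion (1).

\subsection{Formation of loops}
For each $m\geq3$ there is $A_m\in(0,A_0]$ such that $\cM_{b_m^*}$ has no element with $A\leq A_m$. Indeed, a sequence in $\cM_{b_m^*}$ with $A\to0$ would fall under case (b) of Proposition \ref{compact}, contradicting Theorem \ref{HMthm}.

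By Lemma \ref{parity}, it suffices to show that $\cB^+$ is compact when $m(b_m^*-b)$ is smaller than an absolute constant. Suppose not. Then there are pairs $(m_n,b^{(n)})$ with $0<m_n(b^*_{m_n}-b^{(n)})\to0$ for which $\cB^+$ is not compact. We may assume that either $m_n=m$ is constant or $m_n\to\infty$; in the latter case we write $m=\infty$. We have $-m_n\log b^{(n)}-h_{m_n}\to0$, so Lemma \ref{small} applies for large $n$.

By that lemma, a sequence with $A\leq A_0$ cannot have a singular limit. So, by Proposition \ref{compact}, the noncompact set $\cB^+$ is not contained in $\{A\leq A_m\}$. Since $A$ is continuous on the connected set $\cB^+$ and vanishes at $P^+$, there is for each large $n$ a monotone V-state with $A=A_m$.

If $m$ is finite, Proposition \ref{compact} and Lemma \ref{small} yield a limit in $\cM_{b_m^*}$ with $A=A_m$. This contradicts the choice of $A_m$.

If $m=\infty$, Lemma \ref{small} lets us assume that $m_n\Omega_n\to k$ and that the graphs $y_j^n$ converge in $C^1$ to functions of class $C^{3/2}$. Then the functions \eqref{scaled} converge to $\Xi$ in $C^1_{\rm loc}$. The sets $E_j^n$ are the images of $\overline{D_j^n}$ under $z\mapsto z^{m_n}$, so their capacities are $1$ and $(b^{(n)})^{m_n}\to e^{-h_*}$. Capacity is monotone and homogeneous, hence continuous under uniform convergence of $y_j$. So the limit is a degenerate layer with $A=A_\infty$, contradicting Proposition \ref{rigid}. This proves assertion (3).

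\subsection{Separation of the branches}
Let $0<b\leq1-4/m$, so that $m\geq5$. The inequality $\log(1-x)\leq-2x/(2-x)$ with $x=4/m$ gives $b^{m-2}\leq e^{-4}$. Also
\begin{equation}\label{lower}
\frac m2(1-b^2)\geq\max\Big\{\frac52(1-b^2),\,2(1+b)\Big\}>2.35+0.72\,b^2,
\end{equation}
as one sees by using the first entry for $b\leq1/5$ and the second for $b\geq1/5$.

The ratio $\delta_1/\delta_*$ is continuous on $\cM_b$. By \eqref{kernel} it extends continuously to $P^\pm$, with the value $(2m\Omega^\pm-1)/b^m$. By \eqref{lower} we have $2m\Omega^+-1>1$. So this value exceeds $1$ at $P^+$, and by \eqref{roots} it is less than $b^m<1/4$ at $P^-$.

If $\cB^+=\cB^-$, some monotone V-state therefore has $\delta_1=\delta_*/4$. For this state, Lemma \ref{axes}(1) gives $m\Omega\leq1.76$. By \eqref{basic},
\[
m\delta_1\leq\frac{r_2^2}4\leq\min\Big\{\frac14,\ 0.44\,b^2\Big\}.
\]
Hence $r_3^m\geq(1-2\delta_1)^{m/2}\geq1-m\delta_1\geq3/4$, and so $(r_2/r_3)^m\leq\frac{16}3b^m$. Lemma \ref{axes}(2) now yields
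\[
\frac m2(1-b^2)\leq1.76+0.44\,b^2+0.59+2.8\cdot\frac{16}3e^{-4}b^2\leq2.35+0.72\,b^2 .
\]
This contradicts \eqref{lower}. Hence $\cB^+\neq\cB^-$ and (S) holds. This proves assertion (4) and completes the proof of Theorem \ref{main}. \qed

\end{document}
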